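\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\bg}{\mathbb{G}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\cc}{\mathcal{C}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title[Fractal uncertainty for self-affine Cantor sets]{Self-affine Cantor sets without orthogonal subspaces satisfy a fractal uncertainty principle}
\author{Claude}
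\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42B10, 28A80; Secondary 43A25, 81Q50.}
\keywords{Fractal uncertainty principle, self-affine sets, rational subspaces, torsion points}

\begin{abstract}
Let $R$ be an expansive $d\times d$ integer matrix and let $B,L$ be simple digit sets for $R$ and $R^T$. We prove that the discrete Cantor sets generated by $B$ and $L$ satisfy a fractal uncertainty principle if and only if there is no subspace $V$ such that the first limit set contains a translate of $V$ and the second a translate of $V^\perp$. For scalar matrices this was proved by Dyatlov and Jin when $d=1$, and by Cohen, answering a question of Dyatlov, when $d=2$. We settle the problem in every dimension and for every $R$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

In 2016, Dyatlov and Zahl \cite{DZ16} reduced a problem on the resonances of hyperbolic manifolds to an estimate now known as the \emph{fractal uncertainty principle}: a function and its Fourier transform cannot both be concentrated near fractal sets. Bourgain and Dyatlov \cite{BD18} proved it for regular subsets of the line of dimension less than one. They deduced that every convex co-compact hyperbolic surface has an essential spectral gap.

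\medskip

In higher dimensions there is an obstruction, because the Fourier transform of Lebesgue measure on a subspace $V$ is carried by $V^\perp$. The basic question is whether there are others. The standard model for this question is given by the discrete Cantor sets of Dyatlov and Jin \cite{DJ17}, for which the principle yields a spectral gap for open quantum baker's maps. We set up this model for an arbitrary matrix.

\begin{definition}\label{deffup}
Let $R\in M_d(\bz)$ be \emph{expansive}, that is, with all eigenvalues outside the closed unit disc. A \emph{simple digit set} for $R$ is a nonempty subset of $\bz^d$ whose elements are pairwise incongruent modulo $R\bz^d$. Given simple digit sets $B$ for $R$ and $L$ for $R^T$, put
\begin{equation}\label{eqBk}
B_k=B+RB+\dots+R^{k-1}B,\qquad L_k=L+R^TL+\dots+(R^T)^{k-1}L,
\end{equation}
\begin{equation}\label{eqFk}
F_k=|\det R|^{-k/2}\left[e^{-2\pi i\ip{R^{-k}b}{\lambda}}\right]_{\lambda\in L_k,\ b\in B_k}.
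\end{equation}
The matrix $F_k$ is a submatrix of the unitary Fourier matrix of $\bz^d/R^k\bz^d$, so its operator norm is at most $1$. We say that $(R,B,L)$ satisfies a \emph{fractal uncertainty principle} if $\|F_k\|\le c\,\theta^k$ for some $c>0$, some $\theta<1$ and all $k$.
\end{definition}

\begin{definition}
Let $T(R,B)=\{\sum_{j\ge1}R^{-j}b_j:b_j\in B\}$. The \emph{limit sets} of $(R,B,L)$ are
$$X=T(R,B)+\bz^d,\qquad Y=T(R^T,L)+\bz^d.$$
Two sets $X,Y\subset\br^d$ \emph{contain an orthogonal pair} if, for some linear subspace $V$ with $0\le\dim V\le d$, the set $X$ contains a translate of $V$ and the set $Y$ contains a translate of $V^\perp$.
\end{definition}

Our main result says that orthogonal pairs are the only obstruction.

\begin{theorem}\label{thmain}
The triple $(R,B,L)$ satisfies a fractal uncertainty principle if and only if its limit sets contain no orthogonal pair. If they contain one, then $\|F_k\|=1$ for all $k$, and $V$ can be chosen rational, with $R^mV=V$ for some $m\ge1$.
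\end{theorem}

For $R=MI$ and proper subsets $B,L$ of $\{0,\dots,M-1\}^d$, Theorem \ref{thmain} is due to Dyatlov and Jin \cite{DJ17} when $d=1$. Dyatlov raised the planar problem in \cite[Section 6]{Dy19}, and Cohen \cite{Co25a} solved it using the bounds of Ruppert \cite{Ru93} and Beukers and Smyth \cite{BS02} for torsion points on plane curves. For $d\ge3$, as far as we know, only sufficient conditions were available. The Hilbert--Schmidt norm gives decay if $\#B\cdot\#L<|\det R|$, and Backus, Leng and Tao \cite{BLT} improved the corresponding continuous bound under a non-orthogonality condition. Han and Schlag \cite{HS20} treated the case where one set has a product structure, and Cohen \cite{Co25b} the case where one set is porous on lines. These results leave out large sets that both contain lines, such as two Menger sponges (Example \ref{exmenger}). We also know of no earlier characterization for general $R$ in the plane.

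\medskip

The proof applies to all closed invariant sets, and this gives the following statement in $L^2(\br^d)$. Here $\widehat f(\xi)=\int f(x)e^{-2\pi i\ip{x}{\xi}}dx$.

\begin{theorem}\label{thcont}
Let $X,Y\subset\br^d$ be nonempty closed $\bz^d$-periodic sets with $RX\subset X$ and $R^TY\subset Y$, which contain no orthogonal pair. For a ball $U$, put
$$X_k=(X\cap U)+R^{-k}U,\qquad Y_k=(R^T)^k(Y\cap U)+U.$$
Then there are $c>0$ and $\theta<1$ such that $\|\widehat f\|_{L^2(Y_k)}\le c\,\theta^k\|f\|_2$ for all $k$ and all $f\in L^2(\br^d)$ supported in $X_k$.
\end{theorem}

For $R=MI$ this is the usual fractal uncertainty estimate at the scales $h=M^{-k}$. We do not treat the intermediate scales, and our $\theta$ is not explicit.

\medskip

The strategy comes from the theorem of Dutkay, Haussermann and Lai \cite{DHL19} that Hadamard triples generate spectral measures. Hadamard triples are the opposite extreme of our problem: they make $\|F_k\|$ as small as it can be for $\#B=\#L$ (compare \cite{DJ17}). In \cite{DHL19} the obstruction is encoded in a zero set which is invariant under the dynamics. By a theorem of Cerveau, Conze and Raugi \cite{CCR96}, this set contains a periodic family of translates of a rational subspace. That forces the digits to contain complete residue systems along a subspace, and the dimension can then be lowered.

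We follow the same steps with different zero sets, namely those of the polynomials of bounded degree which vanish on the support of an extremal function. An expanding map sends these sets into one another, and a periodic component must lie in a translate of a proper subtorus. Lowering the dimension repeatedly, we localize the function on a coset which its support fills with positive density (Section \ref{seccoset}). Positive density is then upgraded to complete residue systems along a periodic rational subspace (Sections \ref{secprel} and \ref{secproof}).

Other ingredients are borrowed as well. Submultiplicativity and localization by a polynomial multiplier come from \cite{DJ17,Co25a}. The use of a Galois automorphism to study torsion points goes back to \cite{La65}. Its combination with estimates for Hilbert functions such as those of \cite{CP99} is modelled on work of Amoroso and Viada \cite{AV09} and Mart\'inez \cite{Ma19}. We prove the versions we need.

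\section{Preliminaries}\label{secprel}

We write $E^\epsilon$ for the closed $\epsilon$-neighborhood of $E\subset\br^d$. For a subgroup $\Lambda$ of $\bz^d$, let
$$\Lambda^*=\{\xi\in\br^d:\ip b\xi\in\bz\text{ for all }b\in\Lambda\}.$$
Every closed subgroup of $\br^d$ containing $\bz^d$ is of this form for exactly one $\Lambda$. A subspace $V$ is \emph{rational} if it is spanned by $\Lambda_V:=V\cap\bz^d$, and then $\Lambda_V^*=V^\perp+\bz^d$.

If $f:\bz^d\to\bc$ is periodic under a subgroup $\Lambda_0$ of finite index, we put
$$\spec f=\Big\{\xi\in\Lambda_0^*:\sum_{b\in\bz^d/\Lambda_0}f(b)e^{-2\pi i\ip b\xi}\ne0\Big\}.$$

\begin{definition}
A \emph{Cantor sequence} for $R$ is a sequence of nonempty sets $B_k\subset\bz^d$, $k\ge1$, such that $B_1$ is a simple digit set and
\begin{equation}\label{eqcantor}
B_{k+l}\subset B_k+R^kB_l\qquad(k,l\ge1).
\end{equation}
Its \emph{limit set} is $X=\bigcap_n\overline{\bigcup_{k\ge n}(R^{-k}B_k+\bz^d)}$.
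\end{definition}

The sets \eqref{eqBk} are Cantor sequences, with the limit sets defined in the introduction. From now on $(B_k)$ and $(L_k)$ are arbitrary Cantor sequences for $R$ and $R^T$, with limit sets $X$ and $Y$, and $F_k$ is given by \eqref{eqFk}. Since $B_k\subset B_1+\dots+R^{k-1}B_1$, the elements of $B_k$ are incongruent modulo $R^k\bz^d$, and the sets $R^{-k}B_k$ are uniformly bounded. Statements about $(R,B_k,X)$ apply equally to $(R^T,L_k,Y)$.

\begin{lemma}\label{lemlimit}
The set $X$ is closed and $\bz^d$-periodic, and:
\begin{enumerate}
\item[(i)] $RX\subset X$;
\item[(ii)] for every $\epsilon>0$, we have $R^{-k}B_k\subset X^\epsilon$ for all large $k$;
\item[(iii)] there is a compact set $Q$ with $X\subset R^{-k}(B_k+Q)+\bz^d$ for all $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eqcantor}, $R(R^{-k-1}B_{k+1})\subset R^{-k}B_k+\bz^d$, which gives (i). Part (ii) follows from compactness. For (iii), let $Q$ be the closure of $\bigcup_lR^{-l}B_l$, and use $R^{-l-k}B_{l+k}\subset R^{-k}(R^{-l}B_l+B_k)$.
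\end{proof}

\begin{proposition}\label{prsub}
We have $\|F_{k+l}\|\le\|F_k\|\,\|F_l\|$. Hence either $\|F_k\|$ decays exponentially, or $\|F_k\|=1$ for all $k$. Moreover, $\|F_k\|=1$ if and only if there is a nonzero $R^k\bz^d$-periodic function $f$ with
\begin{equation}\label{eqextremal}
\supp f\subset B_k+R^k\bz^d,\qquad\spec f\subset(R^T)^{-k}L_k+\bz^d.
\end{equation}
\end{proposition}

\begin{proof}
Let $b=b'+R^kb''$ and $\lambda=\lambda'+(R^T)^l\lambda''$, where $b'\in B_k$, $b''\in B_l$, $\lambda'\in L_l$ and $\lambda''\in L_k$. Modulo $\bz$,
$$\ip{R^{-k-l}b}{\lambda}\equiv\ip{R^{-l}b''}{\lambda'}+\ip{R^{-k-l}b'}{\lambda'}+\ip{R^{-k}b'}{\lambda''}.$$
So $F_{k+l}$ is a submatrix of the product of $F_k\otimes I$, a diagonal unitary matrix, and $I\otimes F_l$. This proves the inequality. The last assertion follows from Parseval's identity.
\end{proof}

\begin{lemma}\label{lemcompact}
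For every sequence $(\Lambda_j)$ of subgroups of $\bz^d$ there is a subgroup $\Lambda$, which we call a \emph{limit} of the sequence, with the following properties.
\begin{enumerate}
\item[(i)] $\Lambda\subset\Lambda_j$ for infinitely many $j$.
\item[(ii)] If $E$ is closed and $\bz^d$-periodic, $\epsilon_j\to\epsilon\ge0$, and each $E^{\epsilon_j}$ contains a translate of $\Lambda_j^*$, then $E^\epsilon$ contains a translate of $\Lambda^*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Along a subsequence, the indicator functions of the $\Lambda_j$ converge pointwise to that of a subgroup $\Lambda$. As $\Lambda$ is finitely generated, (i) holds. These indicator functions are the Fourier coefficients of the Haar measures of $\Lambda_j^*/\bz^d$ and $\Lambda^*/\bz^d$, so the measures converge weakly. Thus every point of $\Lambda^*$ is a limit of points of $\Lambda_j^*$ along the subsequence. If $y_j+\Lambda_j^*\subset E^{\epsilon_j}$ with $y_j\in[0,1]^d$, then $y+\Lambda^*\subset E^\epsilon$ for any accumulation point $y$ of that subsequence of $(y_j)$.
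\end{proof}

\begin{definition}
For a subgroup $\Lambda$ of $\bz^d$, put $\Lambda^{(k)}=R^{-k}\Lambda\cap\bz^d$ and
$$\rho_k(\Lambda)=\max_{x\in\bz^d}\frac{\#\big(B_k\cap(x+\Lambda+R^k\bz^d)\big)}{[\Lambda:\Lambda\cap R^k\bz^d]}\le1.$$
This is the largest density of $B_k$ in a coset of the image of $\Lambda$ in $\bz^d/R^k\bz^d$. We call $\Lambda$ \emph{thick} if $\inf_k\rho_k(\Lambda)>0$.
\end{definition}

\begin{lemma}\label{lemrho}
\begin{enumerate}
\item[(i)] If $\Lambda'\subset\Lambda$, then $\rho_k(\Lambda)\le\rho_k(\Lambda')\le[\Lambda:\Lambda']\,\rho_k(\Lambda)$.
\item[(ii)] $\rho_{k+l}(\Lambda)\le\rho_k(\Lambda)\,\rho_l(\Lambda^{(k)})$.
\end{enumerate}
In particular, $\rho_k(\Lambda)$ is nonincreasing in $k$. If $\Lambda$ is thick, then so are its subgroups, the groups $\Lambda^{(k)}$, and the subgroups of $\bz^d$ containing $\Lambda$ with finite index.
\end{lemma}

\begin{proof}
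For (i), split a coset of the image of $\Lambda$ into cosets of the image of $\Lambda'$. For (ii), write each element of $B_{k+l}\cap(x+\Lambda+R^{k+l}\bz^d)$ as $b'+R^kb''$ with $b'\in B_k$ and $b''\in B_l$. Then $b'\in x+\Lambda+R^k\bz^d$. Once $b'$ is fixed, any two values of $b''$ differ by an element of
$$\bz^d\cap(R^{-k}\Lambda+R^l\bz^d)=\Lambda^{(k)}+R^l\bz^d.$$
Since $[\Lambda:\Lambda\cap R^{k+l}\bz^d]=[\Lambda:\Lambda\cap R^k\bz^d]\,[\Lambda^{(k)}:\Lambda^{(k)}\cap R^l\bz^d]$, the inequality follows.
\end{proof}

The next proposition shows that a subspace in the limit set forces complete residue systems among the digits. It plays the role of the quasi-product form of \cite{DHL19}.

\begin{proposition}\label{prfiber}
Let $V$ be a rational subspace with $R^mV=V$. The following are equivalent.
\begin{enumerate}
\item[(i)] $X$ contains a translate of $V$.
\item[(ii)] $\Lambda_V$ is thick.
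\item[(iii)] $B_k+R^k\bz^d$ contains a coset of $\Lambda_V$ whenever $m$ divides $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Throughout, $k$ is a multiple of $m$. Suppose $x_0+V\subset X$. By Lemma \ref{lemlimit}(iii), $R^kx_0+V\subset B_k+Q+R^k\bz^d$, and therefore
$$\Lambda_V\subset B_k+R^k\bz^d+\big((Q-R^kx_0)\cap\bz^d\big).$$
The last set has cardinality bounded independently of $k$, so (ii) holds.

Since $\Lambda_V^{(k)}=\Lambda_V$, Lemma \ref{lemrho} gives $\rho_{jk}(\Lambda_V)\le\rho_k(\Lambda_V)^j$ for all $j$. So (ii) forces $\rho_k(\Lambda_V)=1$, which is (iii).

If (iii) holds, then $R^{-k}B_k+\bz^d$ contains $x_k+R^{-k}\Lambda_V$ for some $x_k\in[0,1]^d$. The lattices $R^{-k}\Lambda_V$ become dense in $V$ as $k\to\infty$. Hence $x_0+V\subset X$ for every accumulation point $x_0$ of $(x_k)$.
\end{proof}

\begin{proposition}\label{prperiodic}
If $X$ contains a translate of a subspace $V$, then it contains a translate of a rational subspace $W\supset V$ with $R^mW=W$ for some $m\ge1$.
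\end{proposition}

\begin{proof}
Take $W\supset V$ of maximal dimension such that $X$ contains a translate of $R^kW$ for some $k\ge0$. As $RX\subset X$, this then holds for all large $k$. The closure of $R^kW+\bz^d$ is $\Lambda_k^*$, where $\Lambda_k=\bz^d\cap(R^kW)^\perp$, so $X$ contains a translate of $\Lambda_k^*$ for large $k$. Let $\Lambda$ be a limit of these groups and put $W'=(\spn\Lambda)^\perp$. By Lemma \ref{lemcompact}, $X$ contains a translate of the rational subspace $W'$, and $W'\supset R^kW$ for infinitely many $k$. For each such $k$, maximality gives $R^{-k}W'=W$. Hence $W$ is rational and $R^mW=W$ for some $m\geq1$. Finally, $W=R^{mj}W$ has a translate in $X$ for large $j$.
\end{proof}

\section{Localization on a coset}\label{seccoset}

This section does not involve Cantor sets. Its goal is the following structure theorem for arbitrary periodic functions.

\begin{theorem}\label{thcoset}
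For all $d\ge1$ and $q\ge2$ there is $c=c(d,q)>0$ with the following property. Let $\Lambda_0\subset\bz^d$ be a subgroup of finite index prime to $q$, let $f:\bz^d\to\bc$ be nonzero and $\Lambda_0$-periodic, and let $0<\epsilon\le1$. Then there is a group $\Lambda$ with $\Lambda_0\subset\Lambda\subset\bz^d$ such that
\begin{enumerate}
\item[(i)] $\supp f$ contains at least $c\,\epsilon^d[\Lambda:\Lambda_0]$ of the classes modulo $\Lambda_0$ in some coset of $\Lambda$;
\item[(ii)] $(\spec f)^\epsilon$ contains a translate of $\Lambda^*$.
\end{enumerate}
\end{theorem}

We work in the algebraic torus $\bg=(\bc\setminus\{0\})^d$. Fix real numbers $D_1,\dots,D_d>0$, and for $t>0$ put
$$K_t=\{n\in\bz^d:|n_i|\le tD_i\text{ for all }i\},\qquad\cp_t=\spn\{z^n:n\in K_t\}.$$
Then $\cp_t\cp_{t'}\subset\cp_{t+t'}$. It is essential that none of the constants below depends on the $D_i$. In the next two lemmas, $t$ and the $D_i$ are positive integers.

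\begin{lemma}\label{lempoint}
Let $Z\subset\bg$ be the common zero set of a subset of $\cp_t$, and let $w$ be an isolated point of $Z$. Then some $h\in\cp_{dt}$ vanishes on $Z\setminus\{w\}$ but not at $w$.
\end{lemma}

\begin{proof}
Generic linear combinations $P_1,\dots,P_d$ of the defining functions have $w$ as an isolated common zero. After multiplication by a monomial, they are polynomials of degree at most $2tD_l$ in $z_l$, for each $l$. Changing one variable at a time, write
$$P_i(u)-P_i(z)=\sum_{j=1}^dA_{ij}(z,u)(u_j-z_j),$$
where the $A_{ij}$ are polynomials of degree at most $2tD_l$ in $z_l$.

We use the Grothendieck residue $\Res_w$ with respect to $P_1,\dots,P_d$ \cite[Chapter 5, Section 1]{GH78}. It is a linear functional on the holomorphic germs at $w$ which vanishes on the ideal $(P_1,\dots,P_d)$. By the transformation law, $\Res_w\det(a_{ij})=1$ whenever $P_i(u)=\sum_ja_{ij}(u)(u_j-w_j)$.

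Put $h_0(z)=\Res_w\det A(z,\cdot)$. This is a polynomial of degree at most $2dtD_l$ in $z_l$, and $h_0(w)=1$. Let $z\in Z\setminus\{w\}$. By Cramer's rule, $(u_j-z_j)\det A(z,u)$ lies in $(P_1,\dots,P_d)$ for every $j$. One of the functions $u_j-z_j$ is a unit at $w$, so $h_0(z)=0$. Take $h=h_0\prod_lz_l^{-dtD_l}$.
\end{proof}

The monomials in $\cp_1$ embed $\bg$ in a projective space. For an irreducible closed subvariety $C\subset\bg$ of dimension $e$, let $\deg C\geq1$ be the degree of the closure of its image. In the embedding given by $\cp_t$ the degree is $t^e\deg C$. We need two classical facts \cite[Lecture 18]{Ha92}.
\begin{enumerate}
\item[(D1)] $e$ generic elements of $\cp_t$ have exactly $t^e\deg C$ common zeros on $C$, and these avoid any prescribed proper closed subset of $C$.
\item[(D2)] $\dim(\cp_t|_C)\le t^e\deg C+e$. This is the statement that the degree of an irreducible projective variety exceeds its codimension in its linear span.
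\end{enumerate}
For a finite family $\cc$ of such varieties, let $\deg\cc$ be the sum of their degrees. We fix the constants
$$a=2d^d,\qquad\eta=\frac1{d^2(2a+1)},\qquad\kappa=(dq^a)^d.$$

\begin{lemma}\label{lemcomp}
Let $Z\subset\bg$ be the common zero set of a subset of $\cp_t$, and let $\cc$ be a family of irreducible components of $Z$, all of dimension $e$. If $\cc'\subset\cc$ and $\deg\cc'<\frac1a\deg\cc$, then some $h\in\cp_{dt}$ vanishes on $\bigcup\cc'$ but not on all of $\bigcup\cc$.
\end{lemma}

\begin{proof}
Choose generic $g_1,\dots,g_e\in\cp_t$. By (D1), they have $t^e\deg C$ common zeros on each $C\in\cc$, none of which lies on another component of $Z$. These $t^e\deg\cc$ points are isolated in $Z\cap\{g_1=\dots=g_e=0\}$. By Lemma \ref{lempoint}, each of them is separated from all the others by an element of $\cp_{dt}$. So $\dim(\cp_{dt}|_{\bigcup\cc})\ge t^e\deg\cc$. On the other hand, (D2) gives
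$$\dim(\cp_{dt}|_{\bigcup\cc'})\le\sum_{C\in\cc'}\big((dt)^e\deg C+e\big)\le a\,t^e\deg\cc'<t^e\deg\cc.$$
Thus restriction from $\bigcup\cc$ to $\bigcup\cc'$ has a nonzero kernel.
\end{proof}

We now return to arbitrary $t,D_i>0$. A \emph{torsion set} is a nonempty finite subset of $\bg$ whose coordinates are roots of unity of order prime to $q$. The following dichotomy is the key step.

\begin{proposition}\label{prkey}
Let $S$ be a torsion set, let $E\subset K_t$, and suppose that the monomials $z^n$, $n\in E$, are linearly dependent on $S$. Then one of the following holds.
\begin{enumerate}
\item[(i)] Some $h\in\cp_{\kappa t}$ vanishes at no fewer than $\eta\,\#S$ points of $S$, but not on all of $S$.
\item[(ii)] $z^{n-n'}$ is constant on $S$ for two distinct $n,n'\in E$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove this more generally for finite lists $S$, with points counted according to their repetitions. Replace $D_i$ by $\lfloor tD_i\rfloor$ and $t$ by $1$, and delete the coordinates for which the new $D_i$ is $0$. At least one coordinate remains, as $\#E\ge2$, and lowering $d$ only improves $\eta$ and $\kappa$. So we may assume that the $D_i$ are positive integers and $E\subset K_1$. Suppose that (i) fails:
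\begin{equation}\label{eqrigid}
\text{if $h\in\cp_\kappa$ vanishes at $\eta\,\#S$ or more points of $S$, then $h|_S=0$.}
\end{equation}
Let $\zeta$ be a root of unity of order prime to $q$ whose powers include all coordinates of the points of $S$. By linear algebra, there is a nonzero $P=\sum_{n\in E}c_nz^n$ with coefficients in $\bq(\zeta)$ which vanishes on $S$.

\medskip

\emph{Step 1: the zero sets and their invariance.} For integers $t\ge1$, let $Z_t\subset\bg$ be the common zero set of all elements of $\cp_t$ that vanish on $S$. These sets decrease with $t$, contain $S$, and lie in $\{P=0\}$. Choose a field automorphism $\sigma$ of $\bc$ with $\sigma(\zeta)=\zeta^q$, and define
$$\Psi(z)=\big(\sigma^{-1}(z_1^q),\dots,\sigma^{-1}(z_d^q)\big).$$
The map $\Psi$ fixes every point of $S$. It is a finite morphism followed by a Zariski homeomorphism, so it takes irreducible closed subvarieties to irreducible closed subvarieties of the same dimension. For $g=\sum\gamma_nz^n$ we have
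\begin{equation}\label{eqgalois}
\sigma\big(g(\Psi z)\big)=\sum\sigma(\gamma_n)z^{qn}.
\end{equation}
If $g\in\cp_t$ vanishes on $S$, then the right side belongs to $\cp_{qt}$ and vanishes on $S$. Therefore
\begin{equation}\label{eqinv}
\Psi(Z_{qt})\subset Z_t.
\end{equation}

\medskip

\emph{Step 2: components that persist.} Let $t_j=(dq^a)^j$ for $0\le j\le d$. For $s\in S$, the $d+1$ local dimensions $\dim_sZ_{t_j}$ are nonincreasing in $j$ and lie in $\{0,\dots,d-1\}$, so two consecutive ones agree. Hence there are $j,e\in\{0,\dots,d-1\}$ and a sublist $S_0$ with $\#S_0\ge\#S/d^2$ such that
$$\dim_sZ_{t_j}=\dim_sZ_{t_{j+1}}=e\qquad(s\in S_0).$$
Put $t=t_j$. Let $\cc$ be the family of $e$-dimensional irreducible components of $Z_t$ which are contained in $Z_{dt}$. For $s\in S_0$, choose an $e$-dimensional irreducible component $C_s$ of $Z_{t_{j+1}}$ through $s$. Then
\begin{equation}\label{eqorbit}
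\Psi^i(C_s)\in\cc\qquad(0\le i\le a).
\end{equation}
Indeed, $\Psi^i(C_s)\subset Z_{dt}\subset Z_t$ by \eqref{eqinv}. This variety is irreducible, passes through $s$ and has dimension $e=\dim_sZ_t$, so it is a component of $Z_t$.

\medskip

\emph{Claim:} if $\cc'\subset\cc$ and $\bigcup\cc'$ contains at least $\eta\,\#S$ points of $S$, then $\deg\cc'\ge\frac1a\deg\cc$.

\medskip

\noindent\emph{Proof of claim:} Otherwise Lemma \ref{lemcomp} gives $h\in\cp_{dt}$ which vanishes on $\bigcup\cc'$ but not on $\bigcup\cc$. Since $dt\le\kappa$, \eqref{eqrigid} shows that $h|_S=0$. Then $h$ vanishes on $Z_{dt}\supset\bigcup\cc$, a contradiction.

\medskip

\emph{Step 3: a periodic component.} Let $\Delta=\deg\cc$, and divide $\cc$ into classes as follows. Each component of degree at least $\Delta/(2a)$ is a class by itself. The others are added one at a time to a class, and a new class is begun as soon as the total degree reaches $\Delta/(2a)$. Classes of this second kind have degree less than $\Delta/a$. All classes but at most one have degree at least $\Delta/(2a)$, so there are at most $2a+1$ of them.

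Consequently, one class contains $C_s$ for at least $\#S_0/(2a+1)\ge\eta\,\#S$ points $s\in S_0$. By the claim, it consists of a single component $C$. By \eqref{eqorbit}, the varieties $C,\Psi(C),\dots,\Psi^a(C)$ belong to $\cc$, and they all contain these points $s$. By the claim again, each has degree at least $\Delta/a$, so two of them coincide. We have found $C'\in\cc$ which contains at least $\eta\,\#S$ points of $S$ and satisfies $\Psi^p(C')=C'$ for some $p\ge1$.

\medskip

\emph{Step 4: the periodic component lies in a coset.} Replacing $p$ by a multiple, we may assume that $\sigma^p$ is the identity on $\bq(\zeta)$. Since $P$ vanishes on $C'$, iterating \eqref{eqgalois} gives
\begin{equation}\label{eqpowers}
\sum_{n\in E}c_n(z^n)^{q^{pu}}=0\qquad(z\in C',\ u\ge1).
\end{equation}
Suppose that no $z^{n-n'}$, with $n\ne n'$ in $E$, is constant on $C'$. The smooth locus of $C'$ is a connected complex manifold, dense in $C'$. On it each of these functions is nonconstant and hence open, so the set where it has modulus $1$ is nowhere dense. Thus there is $z\in C'$ at which the numbers $|z^n|$, $n\in E$, are all different. For large $u$, a single nonzero term then dominates the sum in \eqref{eqpowers}, which is impossible.

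So some $z^n-\gamma z^{n'}\in\cp_1$, with $n\ne n'$ in $E$, vanishes on $C'$. By \eqref{eqrigid} it vanishes on $S$, and (ii) holds.
\end{proof}

We now apply the dichotomy repeatedly, lowering the dimension each time the second alternative occurs.

\begin{proposition}\label{prlocal}
There is $c_1=c_1(d,q)\ge1$ with the following property. For every torsion set $S$ there are $h\in\cp_{c_1}$ and a subgroup $\Gamma\subset\bz^d$ such that the set $S'=\{s\in S:h(s)\ne0\}$ satisfies:
\begin{enumerate}
\item[(i)] $z^n$ is constant on $S'$ for every $n\in\Gamma$;
\item[(ii)] $\#S'$ is at least the number of cosets of $\Gamma$ that meet $K_1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call $(S',\Gamma)$ \emph{admissible of rank $r$} if $S'$ is a nonempty subset of $S$, (i) holds, and $\Gamma=\bz^d\cap\spn(n_1,\dots,n_r)$ for linearly independent $n_1,\dots,n_r\in K_2$. The pair $(S,\{0\})$ is admissible of rank $0$, and every admissible pair of rank $d$ satisfies (ii). Put
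$$c_2=d+3\kappa\sum_{i\ge0}(1-\eta)^{i/d}.$$
Suppose that an admissible pair $(S',\Gamma)$ of rank $r$ fails (ii). We will find $g\in\cp_{c_2}$ and $\Gamma'$ such that $(S'\cap\{g\ne0\},\Gamma')$ is admissible of rank $r+1$. This can happen at most $d$ times, so the proposition follows with $c_1=dc_2$, taking for $h$ the product of the functions $g$.

Let $\nu(t)$ be the number of cosets of $\Gamma$ that meet $K_t$. For $0<t\le1$, the set $K_1$ is covered by $\lceil2/t\rceil^d\le(3/t)^d$ integer translates of $K_t$. Hence $\nu(t)\ge(t/3)^d\nu(1)$. With $t_i=\min\{1,3(1-\eta)^{i/d}\}$, we get $\nu(t_i)\ge(1-\eta)^i\nu(1)$.

Put $S_0=S'$, and suppose we have a nonempty set $S_i$ with $\#S_i<(1-\eta)^i\nu(1)$. Choose $E\subset K_{t_i}$ consisting of $\nu(t_i)$ vectors that are incongruent modulo $\Gamma$. As $\#E>\#S_i$, Proposition \ref{prkey} applies. In its first case we obtain $h_i\in\cp_{\kappa t_i}$ such that $S_{i+1}=S_i\cap\{h_i\ne0\}$ is nonempty and $\#S_{i+1}\le(1-\eta)\#S_i$, and we continue. Since $S'$ is finite, the second case occurs for some $i$. It gives $n_{r+1}\in K_2\setminus\Gamma$ such that $z^{n_{r+1}}$ is constant on $S_i$.

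The vectors $n_1,\dots,n_{r+1}$ are linearly independent. Let $\Gamma''$ be the group they generate, and let $\Gamma'=\bz^d\cap\spn\Gamma''$. The finite group $\Gamma'/\Gamma''$ has a set $E'$ of representatives of the form $\sum x_jn_j$ with $|x_j|\le\frac12$, so $E'\subset K_d$. Fix $s_0\in S_i$ and put
$$g_0(z)=\sum_{n\in E'}z^ns_0^{-n}\in\cp_d.$$
For $s\in S_i$, the map $n\mapsto s^ns_0^{-n}$ is a character of $\Gamma'/\Gamma''$. Thus $g_0(s)\ne0$ exactly when $s^n=s_0^n$ for all $n\in\Gamma'$. The function $g=g_0h_0\cdots h_{i-1}$ belongs to $\cp_{c_2}$ and has the required property.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thcoset}]
By Hermite's reduction theorem, the lattice $\Lambda_0^*$ has a basis $v_1,\dots,v_d$ with $\prod|v_i|\le\gamma|\det(v_1,\dots,v_d)|$, where $\gamma\ge1$ depends only on $d$. Write $v(n)=\sum n_iv_i$. Cramer's rule and Hadamard's inequality give $|n_i|\,|v_i|\le\gamma|v(n)|$. Put $\delta=\epsilon/(dc_1)$ and $D_i=\delta/|v_i|$. For $n\in\bz^d$,
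\begin{equation}\label{eqbox}
n\in K_{c_1}\ \Longrightarrow\ |v(n)|\le\epsilon,\qquad|v(n)|\le\delta/\gamma\ \Longrightarrow\ n\in K_1.
\end{equation}

The map $z(b)=(e^{2\pi i\ip b{v_1}},\dots,e^{2\pi i\ip b{v_d}})$ embeds $\bz^d/\Lambda_0$ in $\bg$, and $z(b)^n=e^{2\pi i\ip b{v(n)}}$. Apply Proposition \ref{prlocal} to the torsion set $S=z(\supp f)$, obtaining $h$, $\Gamma$ and $S'$. Define $\Lambda$ by $\Lambda^*=\bz^d+v(\Gamma)$, so that $\Lambda_0\subset\Lambda\subset\bz^d$.

The function $g(b)=f(b)h(z(b))$ is nonzero, and by Proposition \ref{prlocal}(i) it is supported in one coset of $\Lambda$. So the nonempty set $\spec g$ is invariant under translation by $\Lambda^*$. By \eqref{eqbox}, $\spec g\subset(\spec f)^\epsilon$. This proves (ii).

Cover $[0,1]^d$ by at most $(2\gamma\sqrt d/\delta)^d$ cubes of diameter $\delta/\gamma$. By \eqref{eqbox}, the points of $\Lambda_0^*$ in one cube lie in a translate of $v(K_1)$. By Proposition \ref{prlocal}(ii), they meet at most $\#S'$ cosets of $\Lambda^*$. Every coset of $\Lambda^*$ in $\Lambda_0^*$ meets $[0,1]^d$, so
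$$[\Lambda:\Lambda_0]=[\Lambda_0^*:\Lambda^*]\le(2\gamma d^{3/2}c_1/\epsilon)^d\,\#S'.$$
As $\supp g\subset\supp f$ consists of $\#S'$ classes modulo $\Lambda_0$, this proves (i).
\end{proof}

\section{Proof of the theorem}\label{secproof}

We prove Theorem \ref{thmain} for all Cantor sequences. By Proposition \ref{prsub}, the following statement contains it.

\begin{theorem}\label{thgen}
Let $(B_k)$ and $(L_k)$ be Cantor sequences for $R$ and $R^T$, with limit sets $X$ and $Y$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\|F_k\|=1$ for all $k$.
\item[(ii)] There is a rational subspace $V$, with $R^mV=V$ for some $m\ge1$, such that $X$ contains a translate of $V$ and $Y$ contains a translate of $V^\perp$.
\item[(iii)] $X$ and $Y$ contain an orthogonal pair.
\end{enumerate}
\end{theorem}

\begin{proof}
Clearly (ii) implies (iii). The converse follows from Proposition \ref{prperiodic}, since $W\supset V$ implies $W^\perp\subset V^\perp$.

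\medskip

Assume (ii), and let $k$ be a multiple of $m$. The subspace $V^\perp$ is rational and invariant under $(R^T)^m$. By Proposition \ref{prfiber}, there are $b_0,\lambda_0\in\bz^d$ with
$$b_0+\Lambda_V\subset B_k+R^k\bz^d,\qquad\lambda_0+\Lambda_{V^\perp}\subset L_k+(R^T)^k\bz^d.$$
For $\Lambda=\Lambda_V+R^k\bz^d$ we have
$$\Lambda^*=(V^\perp+\bz^d)\cap(R^T)^{-k}\bz^d=(R^T)^{-k}\Lambda_{V^\perp}+\bz^d.$$
Put $\xi_0=(R^T)^{-k}\lambda_0$ and $f(b)=e^{2\pi i\ip b{\xi_0}}\mathbf 1_{b_0+\Lambda}(b)$. Then $\spec f=\xi_0+\Lambda^*$, so \eqref{eqextremal} holds. Thus $\|F_k\|=1$ for all multiples $k$ of $m$, and Proposition \ref{prsub} gives (i).

\medskip

Now assume (i). Call a subgroup $\Lambda\subset\bz^d$ \emph{good} if it is thick and $Y$ contains a translate of $\Lambda^*$. We first show that a good subgroup exists.

Let $q=|\det R|+1$ and fix $0<\epsilon\le1$. For every $k$ there is a nonzero $f$ satisfying \eqref{eqextremal}. For large $k$, Lemma \ref{lemlimit}(ii) gives $\spec f\subset Y^\epsilon$. Theorem \ref{thcoset}, with $\Lambda_0=R^k\bz^d$, yields a group $\Lambda_k$ such that $\rho_k(\Lambda_k)\ge c\,\epsilon^d$ and $Y^{2\epsilon}$ contains a translate of $\Lambda_k^*$. Let $\Lambda(\epsilon)$ be a limit of the groups $\Lambda_k$. By Lemmas \ref{lemcompact} and \ref{lemrho}, $\rho_k(\Lambda(\epsilon))\ge c\,\epsilon^d$ for infinitely many $k$. So $\Lambda(\epsilon)$ is thick, and $Y^{2\epsilon}$ contains a translate of $\Lambda(\epsilon)^*$.

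Next take a limit $\Lambda$ of the sequence $\Lambda(1/j)$. It is a subgroup of a thick group, so it is thick. By Lemma \ref{lemcompact}(ii), $Y$ contains a translate of $\Lambda^*$. Hence $\Lambda$ is good. The same argument shows that any limit of good subgroups is good.

Choose a good subgroup $\Lambda$ of minimal rank, and let $V=\spn\Lambda$. Each $\Lambda^{(k)}$ is thick by Lemma \ref{lemrho}. The group $(R^T)^k\Lambda^*+\bz^d$ is closed, and its annihilator is $\{b\in\bz^d:R^kb\in\Lambda\}=\Lambda^{(k)}$. So it equals $(\Lambda^{(k)})^*$. Since $R^TY\subset Y$, it follows that $\Lambda^{(k)}$ is good.

A limit $\Lambda'$ of the groups $\Lambda^{(k)}$ is therefore good, and has rank at least $\dim V$. It is contained in $\Lambda^{(k)}$, whose span is $R^{-k}V$, for infinitely many $k$. Thus $R^{-k}V=\spn\Lambda'$ for infinitely many $k$, and so $R^mV=V$ for some $m\ge1$.

The group $\Lambda_V$ contains $\Lambda$ with finite index, so it is thick. By Proposition \ref{prfiber}, $X$ contains a translate of $V$. Since $V^\perp\subset\Lambda^*$, the set $Y$ contains a translate of $V^\perp$. This is (ii).
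\end{proof}

\begin{proof}[Proof of Theorem \ref{thcont}]
Let $\overline B$ be a complete set of representatives modulo $R\bz^d$. Define $\overline B_k$ as in \eqref{eqBk}, and let $T=T(R,\overline B)$. Then $T=R^{-k}(\overline B_k+T)$. Also $T+\bz^d=\br^d$, because $R^{-k}\overline B_k+\bz^d=R^{-k}\bz^d$ becomes dense. Put
$$B_k=\{b\in\overline B_k:R^{-k}(b+T)\cap X\ne\emptyset\}.$$
Suppose that $x=R^{-k-l}(b'+R^kb''+\tau)\in X$, with $b'\in\overline B_k$, $b''\in\overline B_l$ and $\tau\in T$. Then $x\in R^{-l}(b''+T)$ and $R^lx-b''\in X\cap R^{-k}(b'+T)$. So $b''\in B_l$ and $b'\in B_k$, which proves \eqref{eqcantor}. The sets $R^{-k}(b+T)$ cover $T$ and their diameters tend to $0$, so $(B_k)$ is a Cantor sequence with limit set $X$. Define $(L_k)$ from $Y$ in the same way. By Theorem \ref{thgen} and Proposition \ref{prsub}, $\|F_k\|$ decays exponentially.

Let $I=[0,1)^d$. By Lemma \ref{lemlimit}(iii), $X_k$ is covered by a bounded number of translates of $R^{-k}(B_k+I)$, and $Y_k$ by a bounded number of translates of $L_k+I$. A translation on one side is a modulation on the other. So it suffices to estimate $\|\widehat f\|_{L^2(L_k+I)}$ for $f$ supported in $R^{-k}(B_k+I)$. For $\lambda\in L_k$ and $y\in I$,
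$$\widehat f(\lambda+y)=|\det R|^{-k}\int_I\sum_{b\in B_k}e^{-2\pi i\ip{R^{-k}(b+x)}{\lambda+y}}f(R^{-k}(b+x))\,dx.$$
For fixed $x$ and $y$, the matrix of exponentials is $|\det R|^{k/2}F_k$ multiplied on each side by a diagonal unitary matrix. The Minkowski and Cauchy--Schwarz inequalities give
$$\sum_{\lambda\in L_k}|\widehat f(\lambda+y)|^2\le\|F_k\|^2\|f\|_2^2.$$
Integrating over $y\in I$ finishes the proof.
\end{proof}

We close with two examples.

\begin{example}\label{exmenger}
Let $R=3I$ on $\br^3$, and let $B=L$ be the $20$ vectors in $\{0,1,2\}^3$ with at most one coordinate equal to $1$. Then $X=Y$ is the periodized Menger sponge. It contains lines, and $\#B\cdot\#L=400>27$. Its projection to each coordinate plane lies in a periodized Sierpi\'nski carpet, which has measure zero. Every plane projects onto at least one coordinate plane, so $X$ contains no plane. In $\br^3$ one of $V$ and $V^\perp$ has dimension at least $2$. Hence the sponge satisfies a fractal uncertainty principle.
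\end{example}

\begin{example}
Suppose that $B$ and $L$ both have fewer than $|\det R|$ elements. By Proposition \ref{prfiber}, neither limit set is $\br^d$. If every power of $R$ has irreducible characteristic polynomial, there are no other periodic rational subspaces to consider, and the fractal uncertainty principle always holds.

If instead $R=\operatorname{diag}(M_1,M_2)$ with $2\le M_1<M_2$ and $B,L\subsetneq\{0,\dots,M_1-1\}\times\{0,\dots,M_2-1\}$, the limit sets are periodized Bedford--McMullen carpets. The only periodic lines are the axes. By Proposition \ref{prfiber}, the principle fails exactly when one of $B,L$ contains a full row and the other a full column.
\end{example}

\end{document}
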